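# Prime Banach spaces with an unconditional basis that contain no $\ell_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive Banach space with a subsymmetric (in particular unconditional) basis which contains no $\ell_p$ and is isomorphic to each of its infinite-dimensional complemented subspaces. This answers the question whether $c_0$ and the $\ell_p$ are the only prime spaces with an unconditional basis. We also obtain a continuum of pairwise totally incomparable, uniformly convex examples. Finally, we show that minimal Orlicz sequence spaces, the classical candidates, need not be prime.

## 1. Introduction

How homogeneous can a Banach lattice be without being classical? For disjoint sequences in Orlicz spaces, Astashkin [As] studies this question using the Lindenstrauss–Tzafriri sets $E_F^\infty$ and $C_F^\infty$. We consider its strongest form for complemented subspaces.

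An infinite-dimensional Banach space is *prime* if it is isomorphic to all its infinite-dimensional complemented subspaces. It is *complementably minimal* if each of its infinite-dimensional closed subspaces contains a copy of the whole space that is complemented in the whole space.

**Previous results.**

- Pełczyński [P] proved that $c_0$ and $\ell_p$, $1\le p<\infty$, are prime. Lindenstrauss [L] added $\ell_\infty$.
- Lindenstrauss and Tzafriri asked whether minimal Orlicz sequence spaces are prime [LT1, §4.b].
- Gowers and Maurey [GM] constructed a new prime space. All its infinite-dimensional complemented subspaces have finite codimension, and it has no unconditional basic sequence. They remarked that a prime space with an unconditional basis "would surely be a genuine example by any standards".
- Schlumprecht's space $S$ is complementably minimal, and Androulakis and Schlumprecht proved that it is "subsequentially prime" [AS]. They record as open whether there are non-classical prime spaces with an unconditional basis. The primeness of $S$ is still listed as open in [BL].
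- Uniformly convex complementably minimal spaces containing no $\ell_p$ were constructed in [CKKM].

**New results.** Scalars are real. A basis is *1-subsymmetric* if it is 1-unconditional and isometrically equivalent to its subsequences.

**Theorem A.** *There is a reflexive, prime, complementably minimal Banach space $X$ with a 1-subsymmetric basis that contains neither $c_0$ nor any $\ell_p$.*

**Theorem B.** *There are uniformly convex spaces $W_\alpha$, $0<\alpha<1$, with all the properties in Theorem A, no two of which have isomorphic infinite-dimensional subspaces.*

The following complement, which to my knowledge is also new, answers the Orlicz question negatively.

**Theorem C.** *For each $1<p<\infty$ there is a minimal Orlicz function $M$ such that $\ell_M$ has a complemented copy of $\ell_p$ but is not isomorphic to $\ell_p$.*

We do not decide whether $S$ is prime, or whether a non-classical prime space can have a symmetric basis.

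**Method.** The main point is to prove $X\cong X\oplus PX$ for every projection $P$. Pełczyński's method uses $X\cong\ell_p(X)$, which is impossible here. Instead we build a complemented subspace of $X$, depending on $P$, out of infinitely many copies of $X$. In the $j$-th copy, each block of a vector is repeated $2^j$ times and divided by $2^j$. Consecutive copies are uniformly equivalent, so the copies can be shifted. Once $j$ is large, a block interacts with the others only through its norm, and this allows $P$ to act boundedly on all copies at once.

The norm is modelled on those of Schlumprecht and of Odell and Schlumprecht [OS]. Lemma 1 develops the idea of Schlumprecht's minimality proof in [AS]. The use of interpolation in §5 follows [CKKM].

## 2. The space

Put $\theta_a=2^{-a^2-1}$ for $a\ge1$. Put $s_1=2$, $s_a=(a+1)^2s_{a-1}$, and $1/p_a+1/s_a=1$. Then $p_a\downarrow1$ and
$$\sum_a a\theta_a<\tfrac13,\qquad \sum_{b>a}\theta_b\le4^{-a}\theta_a,\qquad\sum_a 1/s_a<\infty .$$
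Partition $\mathbb N$ into successive intervals $G_1<G_2<\cdots$ with $|G_m|=m$. The numbers $\max G_m$ are called *levels*.

Call a lattice norm *normalized* if the unit vectors have norm one. Choose normalized lattice norms $|\cdot|_m$ on $\mathbb R^{G_m}$ with the following property.

**(U)** For every finite set $\Omega$ and normalized lattice norm $|\cdot|$ on $\mathbb R^\Omega$, there are infinitely many $m$ admitting an injection $a:\Omega\to G_m$ with
$$\tfrac12|c|\le\Big|\sum_\omega c_\omega e_{a(\omega)}\Big|_m\le|c|\qquad(c\in\mathbb R^\Omega).$$

This is possible because countably many rational polyhedral lattice norms suffice for these approximations, and each can be used infinitely often.

We identify a set $E$ with its coordinate projection. For a lattice norm $\nu$ on $c_{00}$ define
$$V_a^\nu(x)=\max_{E_1<\dots<E_r}\Big(\sum_i\nu(E_ix)^{p_a}\Big)^{1/p_a},\qquad
\gamma_m^\nu(x)=\big|(\theta_aV_a^\nu(x))_{a\in G_m}\big|_m,$$
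where the $E_i$ are intervals and $r$ is arbitrary. Put $\nu^+=\max\{\|\cdot\|_\infty,\sup_m\gamma_m^\nu\}$.

Starting from $\|\cdot\|_\infty$, the iterates of $\nu\mapsto\nu^+$ increase and are bounded by $\|\cdot\|_1$. Let $\|\cdot\|$ be their limit, and omit the superscript when $\nu=\|\cdot\|$. Then
$$\|x\|=\max\{\|x\|_\infty,\ \sup_m\gamma_m(x)\}.$$
Let $X$ be the completion. Its unit vector basis $(e_n)$ is normalized and 1-subsymmetric.

We regard finitely supported vectors as finite strings and write $\bigsqcup_i x_i$ for their concatenation. Multiple indices are ordered lexicographically. Inserting zeros changes neither $\|\cdot\|$ nor $V_a$. The $V_a$ are lattice norms, increasing in $a$, and
$$\max\{\|x\|,\|x\|_{p_a}\}\le V_a(x)\le\min\{\theta_a^{-1}\|x\|,\|x\|_1\}.\tag{1}$$
We also have
$$\big\|(\|x_i\|)_i\big\|\le\Big\|\bigsqcup_i x_i\Big\|,\tag{2}$$
$$\Big(\sum_iV_a(x_i)^{p_a}\Big)^{1/p_a}\le V_a\Big(\bigsqcup_ix_i\Big)\le\Big(\sum_iV_a(x_i)^{p_a}\Big)^{1/p_a}+2\sum_i\|x_i\|,\tag{3}$$
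$$V_b(x)\le\|x\|_{p_{a-1}}+2\theta_a\|x\|_1\qquad(b<a).\tag{4}$$

Inequality (2) follows by induction, with the successive iterates as the outer norm on the left.

The lower bound in (3) is immediate. For the upper bound, intervals lying within one string give the first term, and each string meets at most two of the other intervals.

For (4), let $\mu$ denote its right side. Then $V_b^\mu\le\mu$ for $b<a$. If an iterate satisfies $\nu\le\mu$, then $\gamma_m^\nu\le\frac13\mu+\frac43\theta_a\|\cdot\|_1\le\mu$. Hence $\|\cdot\|\le\mu$, and (4) follows.

## 3. Three lemmas

**Lemma 1 (comparison).** *Let $k_1<k_2<\cdots$ be levels. Suppose that strings $x_n,y_n$ and numbers $t_n\ge0$, $n\le N$, satisfy*
$$\|x_n\|\le Kt_n,\qquad\theta_{k_{n+4}}\|x_n\|_1\le K2^{-n}t_n,\qquad V_a(x_n)\le K(V_a(y_n)+t_n)\quad(a\le k_n).$$
*Then, with an absolute constant $C$,*
$$\Big\|\bigsqcup x_n\Big\|\le CK\Big(\Big\|\bigsqcup y_n\Big\|+\|(t_n)\|\Big).$$

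*Proof.* Divide $x_n$ by $2K$ and append the coordinate $t_n$ to $y_n$. Treat the residue classes modulo 4 separately and relabel. It then suffices to prove $\|\bigsqcup x_n\|\le C\|\bigsqcup y_n\|$ under the assumptions
$$\|x_n\|\le\|y_n\|,\qquad\theta_{k_{n+1}}\|x_n\|_1\le2^{-n}\|y_n\|,\qquad V_a(x_n)\le V_a(y_n)\quad(a\le k_n).$$

For an interval $I\subset[1,N]$, write $x_I=\bigsqcup_{n\in I}x_n$, and similarly $y_I$. Define
$$\|x\|_{>a}=\max\Big\{\|x\|_\infty,\ \sup_m\big|(\theta_bV_b(x)1_{b>a})_{b\in G_m}\big|_m\Big\}\le\|x\|.$$
For $a\in G_m$ put
$$\delta_a=\sum_{b\in G_m}\theta_b,\qquad \kappa_a=\frac{4^{1/s_a}}{1-\delta_a},\qquad C_a=2\prod_{b\ge a}\kappa_b.$$
The product converges because $\sum\delta_a\le\sum b\theta_b<\frac13$. We prove the following by downward induction on $a$.

$(H_a)$: *$V_a(x_I)\le C_aV_a(y_I)$ whenever $k_n\ge a$ for all $n\in I$.*

This is vacuous for $a>k_N$. Let $a\ge0$ and assume $(H_b)$ for all $b>a$. We first claim that every interval $I$ splits into intervals $I'<I''$, possibly empty, with
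$$\|x_I\|_{>a}\le C_{a+1}(\|y_{I'}\|+\|y_{I''}\|).\tag{5}$$
Clearly $\|x_I\|_\infty\le\|y_I\|$. To estimate the $m$-th term of $\|x_I\|_{>a}$, take $I'=\{n\in I:k_n<\min G_m\}$.

- On $I''$ we have $k_n\ge\max G_m$, so $x_{I''}$ contributes at most $C_{a+1}\|y_{I''}\|$ by the induction hypothesis.
- The last index of $I'$ contributes at most $\|y_{I'}\|$.
- Any other $n\in I'$ has $k_{n+1}<\min G_m$, and contributes at most $\theta_{k_{n+1}}\|x_n\|_1\le2^{-n}\|y_{I'}\|$.

There are only finitely many splittings, so (5) follows.

Now let $a\ge1$, write $p=p_a$, and let $I$ be as in $(H_a)$. Choose intervals $E_i$ attaining $V_a(x_I)$. By maximality, each piece $w=E_ix_I$ satisfies $V_a(w)=\|w\|$. Thus $\gamma_m(w)\le\frac13\|w\|$ if $\max G_m<a$, and $\gamma_m(w)\le\delta_a\|w\|+\|w\|_{>a}$ otherwise. Hence
$$\|w\|\le(1-\delta_a)^{-1}\|w\|_{>a}.$$

If $E_i$ meets several strings, split $w$ into its parts $w',w''$ in the first and last of them, and the middle part $x_{I_i}$. By (5) and Hölder's inequality,
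$$\|w\|^p\le(\kappa_aC_{a+1})^p\big(\|w'\|^p+\|w''\|^p+\|y_{I_i'}\|^p+\|y_{I_i''}\|^p\big).$$
Sum over all $i$, including those for which $E_i$ meets only one string. For $n\in I\setminus\bigcup I_i$, the $p$-th powers of the norms of all pieces inside $x_n$ total at most $V_a(x_n)^p\le V_a(y_n)^p$. These singletons $\{n\}$ and the intervals $I_i',I_i''$ are pairwise disjoint. The lower bound in (3) now gives $(H_a)$.

Finally, apply (5) with $a=0$ and $I=[1,N]$. ∎

**Lemma 2.** *$X$ is complementably minimal and reflexive, and contains neither $c_0$ nor any $\ell_p$.*

*Proof.* We use James's blocking argument. Fix a block subspace and $R\ge2$. The subspace contains a normalized sum $x=y_1+\dots+y_R$ of successive vectors with $\|y_i\|\le2/R$. Otherwise, by iteration, sums of $R^l$ successive normalized vectors in it would have norm at most $(R/2)^l$. By (1) and (2) these norms are at least $\theta_aR^{l/p_a}$. This is a contradiction when $R^{1/s_a}<2$ and $l$ is large.

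By (1) and (3), $V_a(x)\le2\theta_a^{-1}R^{-1/s_a}+4$. So we can alternately choose levels $k_n$ and successive normalized vectors $x_n$ in the subspace with
$$V_a(x_n)\le5\quad(a\le k_n),\qquad\theta_{k_{n+1}}\|x_n\|_1\le2^{-n}.$$
Lemma 1 with $y_n=0$, together with (2), shows that $(x_n)$ is equivalent to $(e_n)$.

Take norming functionals $x_n^*$ supported in $\operatorname{supp}x_n$. By (2), $\|(x_n^*(x))_n\|\le\|x\|$. Hence $x\mapsto\sum x_n^*(x)x_n$ is a bounded projection. The principle of small perturbations gives complementable minimality.

If $c_0$ or $\ell_p$ embedded in $X$, the same argument would make $(e_n)$ equivalent to its unit vector basis. This is impossible: $\|e_1+\dots+e_R\|$ is $R^{1-o(1)}$ by (1), and is $o(R)$ by (4). By James's theorem, a space with an unconditional basis containing neither $c_0$ nor $\ell_1$ is reflexive. ∎

Let $u_a$ be the constant string of length $2^{s_a}$ whose coordinates sum to $1/\theta_a$. Then $\|u_a\|_{p_{a-1}}=4^{-a}$ for $a\ge2$.

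**Lemma 3.** *Let $m\ge2$, and let $a_1,\dots,a_d\in G_m$ be distinct and satisfy $|\sum c_ie_{a_i}|_m\le\|c\|$ for all $c\in\mathbb R^d$. For $w\in\mathbb R^d$ put $\widehat w=\bigsqcup_iw_iu_{a_i}$. Then*
$$\|\widehat w\|\le4\|w\|,\qquad V_b(\widehat w)\le4V_b(w)\quad(b<\min G_m).$$

*Proof.* Let $H_i$ be the interval occupied by $u_{a_i}$. For $y$ supported in $\bigcup H_i$ put
$$\pi y=(\theta_{a_i}\|H_iy\|_1)_i,\qquad\varepsilon(y)=\sum_i\|H_iy\|_{p_{a_i-1}},\qquad\mu(y)=3\|\pi y\|+\varepsilon(y).$$
For $b\ge\min G_m$, use $\theta_bV_b(y)\le\sum_i\theta_bV_b(H_iy)$ and sort the terms.

- A term with $b=a_i$ is at most $(\pi y)_i$. Together these contribute at most $\|\pi y\|$ to $\gamma_m(y)$.
- The terms with $b>a_i$ have total at most $\sum_i4^{-a_i}(\pi y)_i\le\|\pi y\|$.
- By (4), the terms with $b<a_i$ have total at most $\sum_{b\in G_m}\theta_b\,(\varepsilon(y)+2m\|\pi y\|)\le\varepsilon(y)+\|\pi y\|$.

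Thus $\gamma_{m'}(y)\le\mu(y)$ for $m'\ge m$. Also $\|y\|_\infty\le\mu(y)$.

For $b<\min G_m$ we claim that
$$V_b^\mu(y)\le3V_b(\pi y)+\varepsilon(y).\tag{6}$$
The $\varepsilon$-part follows from Minkowski's inequality and $p_b\ge p_{a_i-1}$. For the other part, let successive intervals $E_r$ cover $\bigcup H_i$. The family $(\pi E_ry)_r$ is a convex combination of families obtained by assigning each coordinate $(\pi y)_i$ entirely to one $r$ with $E_r\cap H_i\ne\emptyset$. Every such assignment is nondecreasing in $i$, so it splits $\pi y$ into successive pieces. By convexity, $(\sum_r\|\pi E_ry\|^{p_b})^{1/p_b}\le V_b(\pi y)$. This proves (6).

By (6), $\gamma^\mu_{m'}(y)\le\mu(y)$ for $m'<m$. Induction on the iterates now gives $\|y\|\le\mu(y)$. Since $\pi\widehat w=|w|$ and $\varepsilon(\widehat w)\le\|w\|_\infty$, this inequality and (6) prove the lemma. ∎

## 4. Proof of Theorem A

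Fix a nonzero projection $P$ on $X$. We show that $X\cong X\oplus PX$. Constants in $\lesssim$ and $\approx$ may depend on $P$ and on the choices in §4.1, but not on vectors or indices.

### 4.1. Choices

A *pair* is $(v,EPv)$, where $\|v\|=1$ and $E$ is a specified finite interval containing $\operatorname{supp}v$. It lies *beyond $N$* if $\min E>N$. Its *$k$-profile* is the list of integer parts of $V_a(v)$ and $V_a(EPv)$ for $a\le k$.

By (1), there are finitely many $k$-profiles. Call one *recurrent* if it occurs beyond every $N$. There is then a number $N(k)$ beyond which all pairs have recurrent $k$-profiles.

Choose levels $k_1<k_2<\cdots$, integers $0=N_0<N_1<\cdots$ and $0=J_0<J_1<\cdots$, and finite lists $\mathcal R_n$ of pairs. Writing $B_n=(N_{n-1},N_n]$, we require:

- **(a)** $2^{-J_{n-1}/s_a}\le\theta_a$ for $n\ge2$ and $a\le k_n$.
- **(b)** $N_{n-2}\ge N(k_n)$ for $n\ge3$.
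- **(c)** $\|B_{n'}PB_n\|\le2^{-\max(n,n')}$ if $|n-n'|\ge2$.
- **(d)** $\mathcal R_n$ consists of $2^{J_n+1}$ consecutive rounds, each containing one pair of every recurrent $k_n$-profile. The intervals of all pairs in $\mathcal R_1,\mathcal R_2,\dots$, in this order, are successive.
- **(e)** $\theta_{k_{n+4}}L_n\le2^{-n}$, where $L_n$ is the maximum of $N_{n+1}$ and the lengths of the intervals in $\mathcal R_n$.

At stage $n$, choose $k_n$, then $J_{n-1}$, $\mathcal R_{n-1}$ and $N_{n-2}$, whenever their indices are positive. Thus $L_n$ is known before $k_{n+4}$ is chosen. Condition (c) can be met because, for fixed $N'$, both $\|(N,\infty)P[1,N']\|$ and $\|[1,N']P(N,\infty)\|$ tend to zero as $N\to\infty$. The second limit uses that the basis is shrinking.

Put $B_n^+=B_{n-1}\cup B_n\cup B_{n+1}$, with $B_0=\emptyset$.

**Lemma 4.** *Let $z_{n,r}$, $1\le r\le2^{J_n+1}$, be supported in $B_n$, with only finitely many nonzero. Put $w_{n,r}=B_n^+Pz_{n,r}$ and $t_n=\sum_r\|z_{n,r}\|$. Then*
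$$\Big\|\bigsqcup_{n,r}w_{n,r}\Big\|\lesssim\Big\|\bigsqcup_{n,r}z_{n,r}\Big\|+\|(t_n)\|.$$

*Proof.* The triangle inequality handles $n\le2$. Discard these terms and all zero terms, and put $c_{n,r}=\|z_{n,r}\|$. By (b) and (d), round $r$ of $\mathcal R_n$ contains a pair $(v_{n,r},v'_{n,r})$ with the same $k_n$-profile as $(z_{n,r},w_{n,r})/c_{n,r}$.

We suppress the indices. For $a\le k_n$, (3) gives
$$V_a\Big(\bigsqcup_rcv\Big)\le V_a\Big(\bigsqcup_rz\Big)+3t_n,\qquad
V_a\Big(\bigsqcup_rw\Big)\le V_a\Big(\bigsqcup_rcv'\Big)+(1+2\|P\|)t_n.$$
The strings on the left have norm at most $\|P\|t_n$ and $\ell_1$-norm at most $L_n\|P\|t_n$. By (e) and Lemma 1,
$$\Big\|\sum cv\Big\|\lesssim\Big\|\bigsqcup z\Big\|+\|(t_n)\|,\qquad\Big\|\bigsqcup w\Big\|\lesssim\Big\|\sum cv'\Big\|+\|(t_n)\|.$$
Here $v'=EPv$, and the intervals $E$ are disjoint. So $\sum cv'$ is the average of $(\sum\epsilon E)P(\sum\epsilon cv)$ over independent signs $\epsilon=\epsilon_{n,r}$. This standard diagonal argument gives
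$$\Big\|\sum cv'\Big\|\le\|P\|\,\Big\|\sum cv\Big\|,\tag{7}$$
which completes the proof. ∎

### 4.2. The auxiliary space

Consider finitely supported arrays $z=(z_{n,j})_{n\ge1,j\ge0}$ with $z_{n,j}\in\mathbb R^{B_n}$. The $j$-th *column* is $\sum_nz_{n,j}\in X$. Put $i(j)=\min\{i\ge1:j\le J_i\}$, and partition the indices into the finite sets
$$\Lambda_h=\{(n,j):\max(n,i(j))=h\}.$$
For a string $v$, let $D_jv$ be the concatenation of $2^j$ copies of $2^{-j}v$. Define
$$t_h(z)=\sum_{(n,j)\in\Lambda_h}\|z_{n,j}\|,\qquad F(z)=\|(t_h(z))_h\|,\qquad A(z)=\Big\|\bigsqcup_h\bigsqcup_{(n,j)\in\Lambda_h}D_jz_{n,j}\Big\|.$$
Let $Z$ be the completion under the lattice norm $\|z\|_Z=F(z)+A(z)$. Its coordinate vectors form an unconditional basis.

For any integers $j_n$ with $J_{n-1}\le j_n\le J_n+1$, we have
$$\|z\|_Z\approx F(z)+\Big\|\bigsqcup_n\bigsqcup_{j<j_n}D_jz_{n,j}\Big\|.\tag{8}$$
Indeed, the string in (8) is obtained from the one defining $A(z)$ by deleting entries. Every entry deleted from $\Lambda_h$ has $j\ge J_{h-1}$. For such $j$, with $h\ge2$ and $a\le k_h$, (1), (3) and (a) give
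$$V_a(D_jv)\le2^{-j/s_a}V_a(v)+2\|v\|\le3\|v\|.$$
Thus the deleted part $\xi_h$ of the $h$-th string satisfies $V_a(\xi_h)\le3t_h(z)$ and $\|\xi_h\|_1\le N_ht_h(z)$. Lemma 1, with the triangle inequality for $h=1$, gives $\|\bigsqcup\xi_h\|\lesssim F(z)$. This proves (8).

Write $A_0(z)$ for the last term of (8) when $j_n=J_{n-1}$. We shall also use that $F$ changes by a factor of at most 3 if the entries of each $\Lambda_h$ are moved injectively into $\Lambda_{h-1}\cup\Lambda_h\cup\Lambda_{h+1}$.

### 4.3. The shift is an isomorphism

Define $\Sigma(x,z)=z'$ by $z'_{n,0}=B_nx$ and $z'_{n,j+1}=z_{n,j}$. By the last observation,
$$F(z')\approx F(z)+\big\|(\|B_nx\|)_n\big\|,$$
and the final term is at most $\|x\|$ by (2). Since $D_{j+1}v$ consists of two copies of $\frac12D_jv$, subsymmetry gives
$$\Big\|\bigsqcup_n\bigsqcup_{j\le J_n}D_jz'_{n,j}\Big\|\approx\|x\|+\Big\|\bigsqcup_n\bigsqcup_{j<J_n}D_jz_{n,j}\Big\|.$$
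By (8), $\|z'\|_Z\approx\|x\|+\|z\|_Z$. So $\Sigma$ extends to an isomorphism of $X\oplus Z$ onto $Z$. In particular, each column map $Z\to X$ is continuous.

### 4.4. $P$ acts boundedly on all columns at once

Let $P_{n'n}$ send $z$ to the array supported in row $n'$ with entries $B_{n'}Pz_{n,j}$. For $d\in\{-1,0,1\}$ put $T_d=\sum_nP_{n+d,n}$, summing over $n$ with $n+d\ge1$.

We have $F(T_dz)\le3\|P\|F(z)$. The expression $A_0(T_dz)$ involves $B_{n+d}Pz_{n,j}$ only for $j<J_{n+d-1}\le J_n$. Apply Lemma 4 to the lists consisting of $2^j$ copies of $2^{-j}z_{n,j}$ for each $j\le J_n$. This gives $A_0(T_dz)\lesssim\|z\|_Z$. By (8), $T_d$ is bounded.

Next, suppose $z$ is supported in row $n$, and put $\sigma_i=\sum_{i(j)=i}\|z_{n,j}\|$. Then
$$A_0(z)\le F(z)=\|(\sigma_1+\dots+\sigma_n,\sigma_{n+1},\sigma_{n+2},\dots)\|.$$
Consequently
$$\|\sigma\|\lesssim\|z\|_Z\lesssim n\|\sigma\|.\tag{9}$$
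By (c), $\|P_{n'n}\|\lesssim n'2^{-\max(n,n')}$ for $|n-n'|\ge2$. These bounds are summable, so
$$\widetilde P=T_{-1}+T_0+T_1+\sum_{|n-n'|\ge2}P_{n'n}$$
is bounded on $Z$. It acts as $P$ on each column. Hence it is a projection, and $\widetilde P\Sigma=\Sigma(P\oplus\widetilde P)$. Therefore
$$\widetilde PZ\cong PX\oplus\widetilde PZ.\tag{10}$$

### 4.5. $Z$ embeds complementably in $X$

The function $t_h$ is a normalized lattice norm on $\mathbb R^{\Omega_h}$, where
$$\Omega_h=\{(n,j,l):(n,j)\in\Lambda_h,\ l\in B_n\}.$$
Choose $2\le m_1<m_2<\cdots$ and injections $a:\Omega_h\to G_{m_h}$ as in (U) for these norms. Put $k'_h=\min G_{m_h}-1$, which is a level. Taking the $m_h$ large enough, we arrange that
$$s_a\ge J_h\quad(a\in G_{m_h}),\qquad\theta_{k'_{h+1}}N_h\le2^{-h}\theta_{\max G_{m_h}}.$$

For fixed $(n,j)$, the labels $a(n,j,l)$ satisfy the hypothesis of Lemma 3. Use them to define $\widehat z_{n,j}$, and put
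$$x_h=\bigsqcup_{(n,j)\in\Lambda_h}D_j\widehat z_{n,j},\qquad y_h=\bigsqcup_{(n,j)\in\Lambda_h}D_jz_{n,j},\qquad Uz=\bigsqcup_hx_h.$$
All strings keep their full length, including zeros, so $U$ is linear. Lemma 3 and (3) give
$$\|x_h\|\le4t_h(z),\qquad V_b(x_h)\le4V_b(y_h)+8t_h(z)\quad(b\le k_h').$$
Also $\|x_h\|_1\le N_ht_h(z)/\theta_{\max G_{m_h}}$. Lemma 1, with the levels $k'_h$, shows that $U:Z\to X$ is bounded.

Under $U$, a coordinate $\omega=(n,j,l)$ with label $a$ occupies a set $S_\omega$ made of $2^j$ intervals of length $2^{s_a}$. For $x\in c_{00}$ define
$$(Qx)_\omega=\theta_a\sum_{i\in S_\omega}x(i).$$
Then $QU$ is the identity. It remains to bound $F(Qx)$ and $A(Qx)$.

Let $I_h$ be the interval occupied by $x_h$. For $\omega\in\Omega_h$ we have $|S_\omega|\le4^{s_a}$. Hölder's inequality and (1) give $|(Qx)_\omega|\le4\theta_aV_a(I_hx)$. By (U),
$$t_h(Qx)\le8\gamma_{m_h}(I_hx)\le8\|I_hx\|.$$
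Hence $F(Qx)\le8\|x\|$ by (2).

Now replace each of the above intervals $H$ of length $2^{s_a}$ by the single number $\theta_a\sum_{i\in H}x(i)$. This number has modulus at most $2\|Hx\|$. By (2), the resulting string $c$ satisfies $\|c\|\le2\|x\|$.

For each $(n,j)$, the string $c$ contains $2^j$ consecutive substrings whose sum is $(Qx)_{n,j}$. Rotate these substrings cyclically, independently for each $(n,j)$. Such a simultaneous rotation is a sum of two order-preserving partial rearrangements, so it has norm at most 2 on $X$. The average over all rotations is exactly the string defining $A(Qx)$. Thus $A(Qx)\le4\|x\|$, and $Q$ is bounded.

### 4.6. Conclusion

By §4.4 and §4.5, $X\cong\widetilde PZ\oplus X_1$ for some $X_1$. Then (10) gives $X\cong PX\oplus X$. In particular, $X\cong X\oplus X$.

If $Y=PX$ is infinite-dimensional, Lemma 2 gives $Y\cong X\oplus Y_1$ for some $Y_1$. Therefore
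$$Y\cong X\oplus X\oplus Y_1\cong X\oplus Y\cong X.$$
Together with Lemma 2, this proves Theorem A. ∎

## 5. Proof of Theorem B

Fix $0<\alpha<1$, and put $\beta=1-\alpha$ and $1/\rho=\alpha+\beta/2$. For $x,y\ge0$ write $x\circ y=x^\alpha y^\beta$, coordinatewise. An inequality $|w|\le x\circ y$ is a *factorization* of $w$. We always take the factors supported in $\operatorname{supp}w$.

For a lattice norm $\nu$ on finitely supported vectors, the Calderón product with $\ell_2$ is the lattice norm
$$\nu^\sharp(w)=\min\{\nu(x)^\alpha\|y\|_2^\beta:|w|\le x\circ y\}.$$
Two factorizations $x\circ y$ and $x'\circ y'$ of $w$ can be *merged* into the factorization $(x\wedge x')\circ(y\vee y')$.

Let $W=W_\alpha$ be the completion of $c_{00}$ under $\|\cdot\|_W=\|\cdot\|^\sharp$. Unmarked vector norms still refer to $X$. The basis of $W$ is 1-subsymmetric.

### 5.1. Geometry and minimality

By Hölder's inequality, $W$ is $\rho$-convex with constant one. It is also $q$-concave with constant one for $q=2/\beta$. Indeed, if $(\sum|w_i|^q)^{1/q}\le x\circ y$, then $|w_i|\le x\circ(\lambda_i^{1/2}y)$, where $\lambda_i=|w_i|^q/\sum_l|w_l|^q$. A lattice that is $\rho$-convex and $q$-concave with constants one, $1<\rho\le2\le q<\infty$, is uniformly convex [LT2, Theorem 1.f.1].

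Inequality (2) passes to $W$ by restricting factorizations to the blocks. Moreover,
$$\theta_a^\alpha R^{\alpha/p_a+\beta/2}\le\|e_1+\dots+e_R\|_W=o(R^{1/\rho}).\tag{11}$$
So James's argument gives, in every block subspace, normalized sums $w=\sum_{i\le R}w_i$ of successive vectors with $\|w_i\|_W\le2R^{-1/\rho}$. Factor each $w_i$ with $\|y_i\|_2\le R^{-1/2}$ and $\|x_i\|\le2^{1/\alpha}/R$. Given $k$, for large $R$ we obtain from (3) a factorization
$$|w|\le x\circ y,\qquad\|y\|_2\le1,\qquad V_a(x)\le3\cdot2^{1/\alpha}\quad(a\le k).$$

Choose successive such vectors $w^{(n)}$, with factors $x^{(n)},y^{(n)}$, as in Lemma 2. If $|c|\le b\circ d$, then
$$\Big|\sum c_nw^{(n)}\Big|\le\Big(\sum b_nx^{(n)}\Big)\circ\Big(\sum d_ny^{(n)}\Big).$$
Lemma 1 and (2) show that $(w^{(n)})$ is equivalent to the basis of $W$. As in Lemma 2, $W$ is complementably minimal, and by (11) it contains no $c_0$ or $\ell_p$.

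Suppose $W_\alpha$ and $W_{\alpha'}$ had isomorphic infinite-dimensional subspaces. By minimality and subsymmetry, each basis would be equivalent to a block basis of the other. By (2) the two bases would be equivalent, and (11) would force $\alpha=\alpha'$.

### 5.2. Profiles

Let $P$ be a nonzero projection on $W$. Put $V_0=\|\cdot\|$. Let $\Gamma_k(w)$ be the set of $\sigma\in\mathbb N^{k+1}$ for which $w$ has a factorization $x\circ y$ with $\|y\|_2\le1$ and $V_a(x)\le\sigma_a$ for $0\le a\le k$.

Only finitely many sets $\Gamma_k(w)$ occur for $\|w\|_W\le\|P\|$. Indeed, they are upward closed, and by (1) they all contain a fixed point $(K,\dots,K)$. If $\sigma\in\Gamma_k(w)$ has a coordinate below $K$, its witness satisfies $V_a(x)\le K/\theta_k$ for all $a\le k$. So $\Gamma_k(w)$ is determined by its intersection with a fixed finite box.

Rescaling and rounding up give the following rule.

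**(T)** Suppose $\Gamma_k(w)=\Gamma_k(w')$ and $c=\tau^\alpha\eta^\beta$ with $\tau,\eta>0$. If $c|w|\le x\circ y$ with $\|y\|_2\le\eta$, then $c|w'|\le x'\circ y'$ with $\|y'\|_2\le\eta$ and $V_a(x')\le V_a(x)+\tau$ for $0\le a\le k$.

Define pairs using the norm of $W$, and let the $k$-profile of $(v,v')$ be $(\Gamma_k(v),\Gamma_k(v'))$. Make the choices (a)–(e) with these profiles, using the operator norm of $W$ in (c).

**Lemma 5.** *Let $z_{n,r},w_{n,r}$ be as in Lemma 4. Suppose $|z_{n,r}|\le x_{n,r}\circ y_{n,r}$, and put $t_n=\sum_r\|x_{n,r}\|$. If $\|\bigsqcup x_{n,r}\|+\|(t_n)\|\le1$ and $\|\bigsqcup y_{n,r}\|_2\le1$, then $\|\bigsqcup w_{n,r}\|_W\lesssim1$.*

*Proof.* Discard zero terms and the boundedly many terms with $n\le2$. Suppressing the indices, put $c=\|z\|_W\le\|x\|^\alpha\|y\|_2^\beta$, and choose $(v,v')$ as in Lemma 4.

Apply (T) with $\eta=\|y\|_2$, so that $\tau\le\|x\|$. We get $c|v|\le x^{(1)}\circ y^{(1)}$ with
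$$\|y^{(1)}\|_2\le\|y\|_2,\qquad V_a(x^{(1)})\le V_a(x)+\|x\|\quad(0\le a\le k_n).$$
By (3), (e) and Lemma 1, $\|\bigsqcup x^{(1)}\|\lesssim1$. So $\|\sum cv\|_W\lesssim1$. Since (7) also holds in $W$, we get $\|\sum cv'\|_W\lesssim1$.

Factor this last sum. Each $cv'$ also has an individual factorization whose factors have norms at most $\|P\|^{1/\alpha}\|x\|$ and $\|y\|_2$. Merging gives $c|v'|\le x^{(2)}\circ y^{(2)}$ with
$$\Big\|\bigsqcup x^{(2)}\Big\|\lesssim1,\qquad\Big\|\bigsqcup y^{(2)}\Big\|_2\lesssim1,\qquad\|x^{(2)}\|\lesssim\|x\|.$$

Apply (T) again, with $\eta=\|y^{(2)}\|_2+\|y\|_2$. We obtain $|w|\le x^{(3)}\circ y^{(3)}$ with $\|y^{(3)}\|_2\le\eta$ and $V_a(x^{(3)})\le V_a(x^{(2)})+\|x\|$ for $0\le a\le k_n$. Then $\|\bigsqcup y^{(3)}\|_2\lesssim1$. Finally (3), (e) and Lemma 1 give $\|\bigsqcup x^{(3)}\|\lesssim1$. ∎

### 5.3. Primeness

Define $Z$ from $X$ as in §4.2, using the present choices. Estimates (8) and (9), and §4.3 and §4.5, do not involve $P$ and remain valid. Let $Z^\sharp$ be the completion of the arrays under $\|\cdot\|_Z^\sharp$. Since $\Sigma$ only relabels coordinates, it is an isomorphism of $W\oplus Z^\sharp$ onto $Z^\sharp$.

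The maps in §4.5 have the form
$$Ue_\omega=\lambda_\omega1_{S_\omega},\qquad(Qx)_\omega=\lambda_\omega^{-1}\operatorname{avg}_{S_\omega}x.$$
Replacing $\lambda_\omega$ by $|S_\omega|^{-1/2}$ gives contractions on $\ell_2$. By Hölder's inequality, replacing it by $\lambda_\omega^\alpha|S_\omega|^{-\beta/2}$ gives bounded maps $Z^\sharp\to W\to Z^\sharp$ whose composition is the identity.

It remains to bound $\widetilde P$ on $Z^\sharp$. Let $|z|\le x\circ y$, where $\|x\|_Z\le1$ and $\|y\|_2\le1$. Each $B_{n'}Pz_{n,j}$ has a factorization whose factors have norms at most
$$\|B_{n'}PB_n\|^{1/\alpha}\|x_{n,j}\|\qquad\text{and}\qquad\|y_{n,j}\|_2.$$
With (9), this gives $\|P_{n'n}\|\lesssim n'\|B_{n'}PB_n\|$ on $Z^\sharp$, which handles $|n-n'|\ge2$. It also gives $|T_dz|\le x'\circ y'$ with $F(x')\lesssim1$ and $\|y'\|_2\le1$.

Apply Lemma 5 to $2^j$ copies of $2^{-j/\rho}z_{n,j}$ for each $j\le J_n$, factored as $(2^{-j}x_{n,j})\circ(2^{-j/2}y_{n,j})$. It follows that the string formed from $2^j$ copies of $2^{-j/\rho}(T_dz)_{n,j}$, for $j<J_{n-1}$, has a factorization with both factors bounded.

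Average both factors over the cyclic rotations used in §4.5. By concavity of $(x,y)\mapsto x\circ y$, this is still a factorization, and the norms at most double. The averaged factors have the form $\bigsqcup D_jx''_{n,j}$ and $\bigsqcup2^{j/2}D_jy''_{n,j}$. Thus, on the entries with $j<J_{n-1}$,
$$|T_dz|\le x''\circ y'',\qquad A_0(x'')\lesssim1,\qquad\|y''\|_2\lesssim1.$$
Merge this with $x'\circ y'$ on those entries, and keep $x'\circ y'$ elsewhere. By (8), $\|T_dz\|_{Z^\sharp}\lesssim1$.

So $\widetilde P$ is bounded on $Z^\sharp$. The argument of §4.6 now shows that $W$ is prime. ∎

## 6. Proof of Theorem C

For an Orlicz function $M$ put $M_\lambda(t)=M(\lambda t)/M(\lambda)$. Let $E_{M,1}$ be the closure of $\{M_\lambda:0<\lambda\le1\}$ in $C[0,1]$. The function $M$ is *minimal* if $E_{N,1}=E_{M,1}$ for every $N\in E_{M,1}$.

We use a variant of the almost periodic Orlicz functions of [JMST]. That $\ell_p$ can be complemented in $\ell_M$ without $t^p$ being equivalent to a member of $E_{M,1}$ goes back to Kalton [K]. Put
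$$g(s)=\varepsilon\sum_{k\ge1}\frac{\cos(2\pi s/2^k)}k,\qquad M(t)=t^pe^{g(\ln t)-g(0)},\qquad q=\frac{p+1}2.$$
Both $g'$ and $g''$ are uniformly $O(\varepsilon)$. So for small $0<\varepsilon\le1/(2\pi)$, the function $M$ is convex and $M(t)/t^q$ is increasing.

*Minimality.* Let $G$ be the compact group obtained as the closure of $\{(e^{2\pi is/2^k})_k:s\in\mathbb R\}$ in $\mathbb T^{\mathbb N}$. The map $s\mapsto M_{e^s}$ extends continuously to $G$, and dilations correspond to translations. The half-line $s\le0$ is dense in $G$, and so is each of its translates. Hence $M$ is minimal.

*The space is not $\ell_p$.* The mean of $g(0)-g$ over $[-2^K,0]$ is at least $\varepsilon\sum_{k\le K}1/k$. So $M$ is not equivalent to $t^p$ at zero. Since $\ell_p$ has a unique symmetric basis up to equivalence, $\ell_M\not\cong\ell_p$.

*A complemented copy of $\ell_p$.* For $K\ge1$ and $1\le i\le2^K$, put $\lambda_i=e^{-i-2^K}$, suppressing the dependence on $K$. Put $\omega_i(t)=M_{\lambda_i}(t)/t^p$, and let $\mathbb E$ denote the average over $i$. For each real $c$, uniformly in $K$,
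$$\mathbb E\,\omega_i(t)^c\le C(c)\qquad(e^{-2^K}\le t\le1).\tag{12}$$
To see this, expand $\ln\omega_i(t)$ using the series for $g$. The terms with $k>K$ total at most 1 in modulus. For $k\le K$, the $k$-th term is bounded by $2\varepsilon/k$, depends only on $i$ modulo $2^k$, and changes sign when $2^{k-1}$ is added to $i$. These terms are therefore martingale differences $d_k$. Azuma's bound $\mathbb Ee^{c\sum d_k}\le e^{c^2\sum\|d_k\|_\infty^2/2}$ gives (12).

Choose pairwise disjoint sets $S_{K,i}\subset\mathbb N$ with $2^{-K}\le|S_{K,i}|M(\lambda_i)\le2^{1-K}$. Define the biorthogonal system
$$x_K=\sum_i\lambda_i1_{S_{K,i}},\qquad\varphi_K(x)=\mathbb E\,\xi_i,\quad\text{where }\xi_i=\lambda_i^{-1}\operatorname{avg}_{S_{K,i}}x.$$
By (12) and convexity, $\sum_lM(tx_K(l))\le Ct^p+2e^{-2^K}$ for $0\le t\le1$. Thus $e_K\mapsto x_K$ is bounded from $\ell_p$ to $\ell_M$.

Now let $x\ge0$ have norm at most one. Let $r_K$ be the sum of $M(x(l))$ over $l\in\bigcup_iS_{K,i}$, so that $\sum r_K\le1$. By Jensen's inequality, $r_K\ge\mathbb EM_{\lambda_i}(\xi_i)$. Since $\xi\le1+M_\lambda(\xi)$, the number $t=\varphi_K(x)/2$ is at most 1.

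For $\xi_i\ge t>0$ we have $M_{\lambda_i}(\xi_i)\ge(\xi_i/t)^qt^p\omega_i(t)$. If $t\ge e^{-2^K}$, Hölder's inequality and (12) give
$$1\le\mathbb E\big[(\xi_i/t)1_{\xi_i\ge t}\big]\le(r_K/t^p)^{1/q}\big(\mathbb E\,\omega_i(t)^{-1/(q-1)}\big)^{1-1/q}\le C(r_K/t^p)^{1/q}.$$
Hence in all cases $\varphi_K(x)^p\le C(r_K+e^{-2^K})$. So $x\mapsto(\varphi_K(x))_K$ is bounded from $\ell_M$ to $\ell_p$, and $(x_K)$ spans a complemented copy of $\ell_p$. ∎
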